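\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\eps}{\epsilon}
\title[The optimal estimate in Donaldson's theorem]{The optimal estimate in
Donaldson's transversality theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine, up to constant factors, how much transversality can be
guaranteed by a perturbation of size $\delta$ in Donaldson's construction of
symplectic submanifolds. For a line bundle over a manifold of dimension $2n$
the answer is $\delta(\log\log\delta^{-1}/\log\delta^{-1})^{n/2}$, and in the
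underlying effective Sard theorem it is $\delta(\log\delta^{-1})^{-n/2}$. We
also obtain the optimal estimates in every rank and for one-parameter families.
\end{abstract}

\maketitle

\section{Introduction}
Donaldson's symplectic submanifolds \cite{D1} are obtained from a perturbation
theorem: asymptotically holomorphic sections of the high powers of a positive
line bundle can be made $\eta$-transverse to $0$ by a perturbation of size
$\delta$, where $\eta>0$ depends on $\delta$ but not on the power (see
\cite{A1} for higher rank and for families). The proof has a local step and a
global step. The local step is an effective Sard theorem, according to which a
bounded approximately holomorphic map from a ball in $\C^n$ to $\C^m$ becomes
$\eta$-transverse after subtraction of a suitable constant of norm at most
$\delta$, with $\eta=\delta(\log\delta^{-1})^{-p}$ for some $p=p(n,m)$. The
global step applies this result in several rounds, over families of
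well-separated balls. Each round costs a further power of the logarithm, and
the number of rounds grows as $\delta\to0$.

The local theorem is due to Donaldson \cite{D1,D2}, whose proof builds on
Yomdin's work on near-critical values \cite{Y}. Auroux found a simpler argument
for $m>n$ \cite{A2}, and showed in \cite{A3} that similar ideas handle every
rank if affine perturbations are allowed in place of constant ones. Variants
appear in \cite{GP} and \cite{M1}. These statements leave the exponent $p$
unspecified, although degree counts like those of \cite{A2,GP} suggest the
value $n/2$ for affine perturbations of scalar functions. Recently Hedenmalm
and Xie obtained the exponent $1/2$ for affine perturbations when $n=m=1$
(Proposition 4.3.5 of \cite{HX}). We do not know of an earlier proof that a
logarithmic loss must occur.

The purpose of this paper is to find the exact order of magnitude of $\eta$, in
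both the local and the global problem, for all $n$ and $m$ (\S 2). In the local
problem the optimal estimate is achieved by constant perturbations (\S 3). The
proof uses neither real algebraic geometry nor approximation by polynomials: it
compares Lelong's lower bound for the volume of an analytic set with an upper
bound for a Monge--Amp\`ere mass. In the global problem we replace the
iteration by a single random perturbation and the Lov\'asz local lemma (\S 4).
The resulting estimate is slightly better than the local one. Finally we
construct examples showing that neither estimate can be improved, even if
arbitrary $C^1$-small perturbations are allowed (\S 5).

\section{Statement of the results}

Our setting is that of \cite{D1} and \cite{A3}. We fix a compact symplectic
manifold $(X^{2n},\omega)$ with a compatible almost-complex structure $J$ and
associated metric $g$, a Hermitian line bundle $L$ with a connection of
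curvature $-i\omega$, and a Hermitian vector bundle $E$ of rank $m$ with a
Hermitian connection. Set $E_k=E\otimes L^{\otimes k}$. Distances and
derivatives on $X$ are measured with $g_k=k\,g$, linear maps carry the operator
norm, and $|s|_{C^p}=\max_{j\le p}\sup|\nabla^js|$.

We treat single sections and one-parameter families together. Fix
$r\in\{0,1\}$, and let $T$ be a point if $r=0$ and the interval $[0,1]$ if
$r=1$. A {\em family} of maps or sections is always indexed by $t\in T$, and is
continuous in $t$ for the $C^1$ norm.

\begin{definition}
Families $s_{k,t}$ of sections of $E_k$, given for large $k$, are {\em
asymptotically holomorphic} if for every $p\ge0$ the quantities
$|s_{k,t}|_{C^p}$ and $k^{1/2}|\dbar s_{k,t}|_{C^p}$ are bounded independently
of $k$ and $t$.
\end{definition}

For a real linear map $A$ between Euclidean spaces, let $\mu(A)$ be the minimum
of $|v\circ A|$ over all unit covectors $v$ on the target. Thus $\mu(A)>\eta$
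exactly when $A$ has a right inverse of norm less than $\eta^{-1}$.

\begin{definition}
A section or map $s$ is {\em $\eta$-transverse to $0$} over a set if
$\mu(\nabla s(x))>\eta$ at each point $x$ of this set where $|s(x)|<\eta$.
\end{definition}

Since $\mu$ is $1$-Lipschitz, a perturbation of $C^1$ norm at most $\eta'<\eta$
turns an $\eta$-transverse section into an $(\eta-\eta')$-transverse one.
Moreover, for a complex linear map the minimum defining $\mu$ can be taken over
complex covectors. Hence, if $s$ fails to be $\eta$-transverse at a point $x$
where $|\dbar s|\le\eta$, then
\begin{equation}\label{fail}
|s(x)|<\eta\quad\mbox{and}\quad |v\circ\partial s(x)|\le2\eta
\quad\mbox{for some complex unit covector }v.
\end{equation}

Throughout the paper we write
$$\ell=\log\delta^{-1},\qquad q=\max(1,m-n),\qquad \gamma=\frac{n}{2q-r}.$$
In particular, when $m\le n+1$ we have $\gamma=n/2$ for single sections and
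$\gamma=n$ for one-parameter families.

\begin{theorem}
There exist constants $c,C,\delta_0>0$, depending only on the geometric data
fixed above, with the following properties.

{\rm (a)} Let $s_{k,t}$ be asymptotically holomorphic families of sections of
$E_k$ with $|s_{k,t}|\le1$, and let $0<\delta<\delta_0$. Then for large $k$
there exist asymptotically holomorphic families $\tau_{k,t}$ with
$|\tau_{k,t}|_{C^2}\le\delta$ such that, for all $t$, the section
$s_{k,t}+\tau_{k,t}$ is $\eta$-transverse to $0$ over $X$, where
$$\eta=c\,\delta\,(\log\ell/\ell)^{\gamma}.$$

{\rm (b)} There exist asymptotically holomorphic families $s_{k,t}$ with
$|s_{k,t}|\le1$ such that the following holds for every $\delta\in(0,\delta_0)$
and all $k\ge k_0(\delta)$. For any family $\tau_t$ of $C^1$ sections of $E_k$
with $|\tau_t|_{C^1}\le\delta$, there is a value of $t$ for which
$s_{k,t}+\tau_t$ is not $C\delta(\log\ell/\ell)^\gamma$-transverse to $0$.
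\end{theorem}

Taking $E=\C$, $r=0$ and $s_k=0$ in (a), one recovers Donaldson's existence
theorem (Theorem 1 of \cite{A3}). For the local statement, let $B\subset B^+$
be the balls of radii $1$ and $\frac{11}{10}$ centered at the origin of $\C^n$.

\begin{theorem}
There exist constants $c,C,\delta_0>0$, depending only on $n$ and $m$, with the
following properties.

{\rm (a)} Let $0<\delta<\frac14$ and $\eta=c\,\delta\,\ell^{-\gamma}$. Let
$f_t:B^+\to\C^m$ be a family of smooth maps with $|f_t|_{C^0(B^+)}\le1$ and
$|\dbar f_t|_{C^1(B^+)}\le\eta$. Then there exist $w_t\in\C^m$, continuous in
$t$, such that $|w_t|\le\delta$ and $f_t-w_t$ is $\eta$-transverse to $0$ over
$B$ for all $t$.

{\rm (b)} For every $\delta\in(0,\delta_0)$ there is a family of complex
polynomial maps $f_t:\C^n\to\C^m$ with $|f_t|_{C^1(B^+)}\le1$ such that the
following holds. For any family of $C^1$ maps $\tau_t:B\to\C^m$ with
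$|\tau_t|_{C^1}\le\delta$, there is a value of $t$ for which $f_t+\tau_t$ is
not $C\delta\,\ell^{-\gamma}$-transverse to $0$ over $B$.
\end{theorem}

Consequently Propositions 1, 3 and 4 of \cite{A3} hold, for small $\delta$, with
any exponent larger than $\gamma$, and they fail for every exponent smaller
than $\gamma$. Affine perturbations therefore gain at most a constant factor
over constant ones.

In the proofs, $C$ denotes a constant which may change from line to line. It
depends only on $n$ and $m$, and also on the geometric data when $X$ is
involved. It never depends on $\delta$, $\eta$, $k$, or the small constant $c$
of the theorems, which is chosen afterwards. We always set $\eps=\eta/\delta$.

\section{The local result}

We begin with two standard facts about volumes of complex submanifolds. Write
$dd^c=i\partial\dbar$. The first fact is a form of the
Chern--Levine--Nirenberg inequality in which we keep track of each radius.

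\begin{lemma}
Let $\Delta\subset\Delta^+$ be concentric polydiscs in $\C^N$ with radii
$\rho_j<\rho_j^+$. Let $\phi$ be smooth and plurisubharmonic near the closure
of $\Delta^+$, with $0\le\phi\le A$ on $\Delta^+$ for some $A\ge1$. Then
$$\int_\Delta(dd^c\phi)^N\le C_N\prod_{j=1}^N
\Bigl(1+\frac{A}{\log(\rho_j^+/\rho_j)}\Bigr).$$
\end{lemma}

\proof
Assume that the center is $0$. Let $b=\log(N+2)$, let $d_j$ be the smallest
integer with $2d_j\log(\rho_j^+/\rho_j)>A+b$, and set
$\psi(\xi)=\log(1+\sum|\xi_j/\rho_j|^{2d_j})$. Then $\psi<\phi+b$ on $\Delta$
and $\psi>\phi+b$ on $\partial\Delta^+$. The comparison principle \cite{BT}
states that if $u_1,u_2$ are bounded plurisubharmonic functions on a bounded
domain, with $\liminf(u_1-u_2)\ge0$ at the boundary, then
$\int_{\{u_1<u_2\}}(dd^cu_2)^N\le\int_{\{u_1<u_2\}}(dd^cu_1)^N$. Hence
$\int_\Delta(dd^c\phi)^N\le\int_{\C^N}(dd^c\psi)^N$. The last integral is a
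constant multiple of $\prod d_j$, because $dd^c\psi$ is the pullback of the
Fubini--Study form by a map of that degree.
\endproof

\begin{lemma}
Let $G(\xi)=(\xi,\Psi(\xi))$, where $\Psi$ is a holomorphic map defined on an
open subset of $\C^N$ which contains the closed ball of radius $\rho$ around
each point of a set $S$. Let $S'$ be an open set containing all $\xi$ such that
$\dist(G(\xi),G(S))<\rho$. Then there is a subset $S_0\subset S$ with at most
$C_N\rho^{-2N}\int_{S'}(dd^c|G|^2)^N$ elements such that every point of $G(S)$
lies within distance $\rho$ of $G(S_0)$.
\end{lemma}

\proof
Let $G(S_0)$ be a maximal $\rho$-separated subset of $G(S)$. The open balls of
radius $\rho/2$ centered at its points are disjoint. In each of them the graph
of $\Psi$ is a closed complex submanifold passing through the center, and it
lies over $S'$. By Lelong's inequality (\cite{De}, Chapter III), its volume in
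such a ball is at least that of a flat $N$-dimensional complex ball of the same
radius. The volume form of the graph is a constant multiple of
$(dd^c|G|^2)^N$.
\endproof

The two lemmas are linked by the elementary inequality
\begin{equation}\label{FS}
dd^c|H|^2\le(1+|H|^2)^2\,dd^c\log(1+|H|^2),
\end{equation}
valid for any holomorphic map $H$ to a Hermitian vector space.

As in \S 4 of \cite{A3}, we introduce extra variables to record a linear
relation between the components of a differential. If $m\le n$, set $N=n+m-1$,
write $\xi=(z,\lambda)\in\C^n\times\C^{m-1}$ and $v=(\lambda,1)\in\C^m$, and
define for a map $h$ to $\C^m$
$$\Phi[h](\xi)=\bigl(h(z),\,v\cdot\partial h(z)\bigr)\in\C^m\times\C^n,\qquad
v\cdot\partial h={\textstyle\sum_j}\,v_j\,\partial h^j.$$
Up to a scalar factor and one of $m$ permutations of the coordinates, every
nonzero covector on $\C^m$ has the form $v$ with all $|\lambda_j|\le1$. If
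$m>n$, set $N=n$, $\xi=z$ and $\Phi[h]=h$. In that case the variables
$\lambda$, $v$ and the components $v\cdot\partial h$ are to be deleted from all
formulas below, and $|v|$ is to be read as $1$. In both cases $\Phi[h]$ depends
on $N$ complex variables and takes values in $\C^{N+q}$.

\begin{proposition}
Let $h$ be a holomorphic map from the ball $B'$ of radius $\frac{21}{20}$ in
$\C^n$ to $\C^m$, with $|h|\le2$, and let $0<\eta\le\delta\le\frac14$. The set
of all $w$ with $|w|\le\delta$ such that $h-w$ is not $\eta$-transverse to $0$
over $B$ can be covered by $C(\log\eta^{-1})^n\eps^{-2(m-q)}$ balls of radius
$2\eta$.
\end{proposition}

\proof
Cover $B$ by a bounded number of polydiscs $U$ of radius $\rho=1/(100\sqrt n)$
centered in $B$. The concentric polydiscs $4U$ stay away from $\partial B'$, so
that $|\partial h|\le C$ on them. It suffices to consider one $U$ and one
ordering of the coordinates of $\C^m$. Set $u=h/\eta$,
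$p=v\cdot\partial h/\eta$ and $G=(z,\lambda,u,p)$, and let
\begin{align*}
S&=\{z\in U,\ |\lambda_j|\le1,\ |u|\le2/\eps,\ |p|\le\sqrt m\},\\
S'&=\{z\in2U,\ |\lambda_j|<2,\ |u|<3/\eps,\ |p|<\sqrt m+1\}.
\end{align*}
Each value $w$ under consideration lies within $\eta$ of $h(z)$ for some
$(z,\lambda)\in S$. By Lemma 2, it is enough to prove that
\begin{equation}\label{locvol}
\int_{S'}(dd^c|G|^2)^N\le C(\log\eta^{-1})^n\,\eps^{-2(m-q)}.
\end{equation}

Let $u'=(u_1,\dots,u_{m-q})$, $\alpha=dd^c(|z|^2+|\lambda|^2+|p|^2)$ and
$\beta=dd^c|u'|^2$. The key point is that, when $m\le n$, the definition of $p$
gives the contact relation
$$du_m=\sum_{i=1}^np_i\,dz_i-\sum_{j=1}^{m-1}\lambda_j\,du_j,$$
whose coefficients are bounded on $S'$. Therefore
$dd^c|G|^2\le C(\alpha+\beta)$ on $S'$. When $m>n$ the power
$\beta^{n+1}$ vanishes for dimensional reasons, so in that case we take $u'=u$
instead, and the same inequality is trivial. In both cases $\beta^{m-q+1}=0$,
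and the binomial expansion gives
$$(\alpha+\beta)^N\le\eps^{-2(m-q)}(\alpha+\eps^2\beta)^N.$$
Now $\alpha+\eps^2\beta=dd^c|H|^2$, where $H=(z,\lambda,p,\eps u')$ is bounded
by $C$ on $S'$. By (\ref{FS}), this form is at most $C\,dd^c\phi$ on $S'$, with
$\phi=\log(1+|H|^2)$.

On the polydisc $\Delta^+=4U\times\{|\lambda_j|<\eta^{-1}\}$ we have
$|H|\le C\eta^{-2}$, hence $0\le\phi\le C\log\eta^{-1}$. Apply Lemma 1 with
$\Delta=2U\times\{|\lambda_j|<2\}$. Each variable $z_i$ contributes a factor
$C\log\eta^{-1}$. Each variable $\lambda_j$ contributes a bounded factor, since
$\log(1/2\eta)\ge\frac12\log\eta^{-1}$. This proves (\ref{locvol}).
\endproof

We will use two probabilistic facts. The first is the Lov\'asz local lemma
(\cite{EL}; see Corollary 5.1.2 of \cite{AS}).

\begin{lemma}
Consider finitely many events, each of probability at most $\pi_0$. Assume that
each event is independent of the collection formed by all the others except at
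most $\kappa$ of them. If $e\,\pi_0(\kappa+1)\le1$, then with positive
probability none of the events occurs.
\end{lemma}

For the second, let $w,w'$ be independent and uniformly distributed in the ball
of radius $\delta$ of a Hermitian space of bounded dimension, and let $A$ be a
linear map from this space to $\C^j$ with a right inverse of norm at most $C$.
Then for any $b\in\C^j$ and $\theta\in[0,1]$,
\begin{equation}\label{small}
\mathrm{Prob}\bigl(|b+A((1-\theta)w+\theta w')|\le C\eta\bigr)\le C'\eps^{2j}.
\end{equation}
Indeed, once we condition on the variable with the smaller coefficient, the
component of the other one orthogonal to $\ker A$ is confined to a ball of
radius $2C^2\eta$. We denote by $\Sigma$ the set of multiples of $\eps$ in
$[0,1]$; it has at most $2/\eps$ elements.

\proof[Proof of Theorem 2 {\rm (a)}]
Assume first that $r=1$. Choose a subdivision $0=t_0<\dots<t_I=1$ such that
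$|f_t-f_{t_i}|_{C^1(B)}\le\eta$ for $t\in[t_{i-1},t_i]$. By solving a
$\dbar$-equation (Lemma 28 of \cite{D1}), we find holomorphic maps $h_i$ on
$B'$ with $|f_{t_i}-h_i|_{C^1(B')}\le K\eta$, where $K$ depends only on $n$ and
$m$. Set $\eta'=(K+2)\eta$. If $c$ is small, then $|h_i|\le2$ and
$\eta'\le\delta$. Let $Z_i$ be the set of $w$ with $|w|\le\delta$ such that
$h_i-w$ is not $\eta'$-transverse over $B$. By Proposition 1 it is covered by
$C(\log\eta^{-1})^n\eps^{-2(m-q)}$ balls of radius $2\eta'$.

Choose $w_0,\dots,w_I$ independently and uniformly in the ball of radius
$\delta$. If the segment $[w_{i-1},w_i]$ meets $Z_i$, then for some
$\theta\in\Sigma$ the point $(1-\theta)w_{i-1}+\theta w_i$ lies within $C\eta$
of the center of one of these balls. By (\ref{small}), this event has
probability at most
$$C\,\eps^{-r}(\log\eta^{-1})^n\eps^{-2(m-q)}\eps^{2m}
=C(\log\eta^{-1})^n\eps^{2q-r}\le C(\log c^{-1})^n\,c^{2q-r}.$$
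Here we have used $\eps=c\,\ell^{-\gamma}$, and
$\log\eta^{-1}\le(2+\gamma)\,\ell\log c^{-1}$ for $c\le1/e$. For small $c$,
Lemma 3 with $\kappa=2$ provides a choice for which no segment meets the
corresponding $Z_i$. Let $w_t$ be the piecewise affine path with
$w_{t_i}=w_i$. For $t\in[t_{i-1},t_i]$ the map $h_i-w_t$ is $\eta'$-transverse,
so $f_t-w_t$ is $\eta$-transverse.

If $r=0$ there is a single set $Z$ and a single random point $w$, and the same
computation shows that $w\in Z$ with probability less than $1$.
\endproof

\section{The global result}

We recall the local description of $E_k$ (\cite{D1}, \S 2; see also Lemmas 1
and 2 of \cite{A3}). Around any $x\in X$ there are complex Darboux coordinates
$z$ for $k\omega$, obtained by rescaling Darboux coordinates for $\omega$ which
are complex linear at $x$. In a suitable unitary trivialization the connection
of $L^{\otimes k}$ is
$$\nabla^0=d+{\textstyle\frac14\sum}(z_j\,d\bar z_j-\bar z_j\,dz_j)
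=\partial^0+\dbar^0,$$
where the splitting refers to the standard complex structure. We trivialize $E$
by parallel transport along rays. Then $g_k$, $J$ and the connection of $E_k$
differ from the Euclidean metric, the standard complex structure and $\nabla^0$
by $O(k^{-1/2}(1+|z|))$, together with all their derivatives and uniformly in
$x$. We call $(\C^n\times\C^m,\nabla^0)$ the {\em model bundle}. Its
holomorphic sections are the products $f(z)e^{-|z|^2/4}$ with $f$ entire.

Fix a cut-off function $\chi$ with values in $[0,1]$, equal to $1$ on the unit
ball and supported in the ball of radius $2$. For an entire map
$f:\C^n\to\C^m$, set $\|f\|=\sup|f(z)|e^{-|z|^2/16}$, and define a section of
$E_k$, in the chart centered at $x$, by
$$\sigma_{k,x}[f]=\chi(k^{-1/6}z)\,f(z)\,e^{-|z|^2/4}.$$

\begin{lemma}
For large $k$, at every point $y\in X$ and for every $p\ge0$,
$$|\nabla^p\sigma_{k,x}[f]|+k^{1/2}|\nabla^p\dbar\sigma_{k,x}[f]|\le
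C_p\,\|f\|\,e^{-\dist(x,y)^2/32}.$$
\end{lemma}

\proof
This is the computation of Proposition 11 of \cite{D1}. By the Cauchy
inequalities, each derivative of $f$ is bounded by a constant times
$\|f\|e^{|z|^2/8}$. The coefficients of $\nabla^p$ and of
$k^{1/2}\nabla^p(\dbar-\dbar^0)$ grow at most polynomially in $|z|$, and
$k^{1/2}\le|z|^3$ wherever the cut-off is not locally constant. So the left-hand
side is at most $C_p\|f\|e^{-|z|^2/10}$. Finally $\dist(x,y)\le\frac32|z|$ on
the support.
\endproof

For $y\in X$ and a complex unit covector $v$ on the fiber $(E_k)_y$, set
$$\Theta[s](y,v)=(s(y),\,v\circ\partial s(y)).$$
As before, only the first component is kept if $m>n$, so that $\Theta[s](y,v)$
lies in a space of complex dimension $N+q$. Let $R=\ell^{1/4}$. The next result
shows that, over a ball of radius $R$, the transversality of all small
perturbations of a given section can be tested at a controlled number of
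points.

\begin{proposition}
There exist $C,K,\delta_0>0$, depending only on $n$ and $m$, with the following
property. Let $s_{k,t}$ be as in Theorem 1 {\rm (a)}, and let
$0<\eta<\delta<\delta_0$. If $k$ is large enough, then for all $x\in X$ and
$t\in T$ there is a set $\mathcal N(x,t)$ of at most
$C(\ell/\log\ell)^n\eps^{-2N}$ pairs $(y,v)$, with $\dist(x,y)\le3R$, such that
the following holds for every section $\tau$ with $|\tau|_{C^2}\le\delta$. If
$|\Theta[s_{k,t}+\tau]|\le4\eta$ at some pair $(y,v)$ with $\dist(x,y)\le R$,
then $|\Theta[s_{k,t}+\tau]|\le K\eta$ at some pair in $\mathcal N(x,t)$.
\end{proposition}

\proof
We first pass to the model bundle, using limit sections as in \cite{M2}. For
large $k$ and all $x,t$, there is a holomorphic section $s^0$ of the model
bundle over $\C^n$, with $|s^0|\le1$, which is within $\eta$ of $s_{k,t}$ in
$C^1$ norm over $\{|z|\le3R\}$. Otherwise we could find a sequence of
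counterexamples with $k\to\infty$. By Definition 1 and the Arzel\`a--Ascoli
theorem, a subsequence would converge in $C^1$ on compact sets to a section
with $|s^0|\le1$ and $\dbar^0s^0=0$, a contradiction. The Cauchy inequalities
will give $|\partial^0s^0|\le C$ (see below).

For a section $s$ of the model bundle, write
$\Theta^0[s](\xi)=(s(z),v\cdot\partial^0s(z))$, with $v=(\lambda,1)$. Recall
that $R$ and $\eta$ are fixed while $k\to\infty$. So for large $k$, replacing
$s_{k,t}$ by $s^0$ and $\partial$ by $\partial^0$ creates errors of at most
$C\eta$, the section $\tau$ has $C^2$ norm at most $2\delta$ for $\nabla^0$
over $\{|z|\le3R\}$, and the ratio of $|z|$ to the distance from $x$ is close
to $1$. Taking a union over $m$ orderings of the coordinates, we are reduced to
the following task. We must find $C(\ell/\log\ell)^n\eps^{-2N}$ points $\xi$,
with $|z|\le2R+1$ and $|\lambda_j|\le1$, such that if
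\begin{equation}\label{bad}
|\Theta^0[s^0+\tau](\xi)|\le C\eta
\end{equation}
for some $\xi$ with $|z|\le2R$ and $|\lambda_j|\le1$, then (\ref{bad}) holds,
with a larger constant, at one of these points.

For $a\in\C^n$, let $e_a=\exp(\frac12\bar a\cdot z-\frac14|a|^2-\frac14|z|^2)$.
Then $|e_a|=e^{-|z-a|^2/4}$ and
$\nabla^0e_a=-\frac12e_a\sum(\bar z_j-\bar a_j)dz_j$. The map $s^0/e_a$ is
entire and bounded by $e^{1/4}$ on the unit ball centered at $a$, which gives
the bound on $\partial^0s^0(a)$ announced above. Set $\Phi_a[s]=\Phi[s/e_a]$,
so that
$$e_a\,\Phi_a[s]=\bigl(s,\ v\cdot\partial^0s+{\textstyle\frac12}(v\cdot s)
\,\overline{(z-a)}\,\bigr).$$
It follows that
\begin{equation}\label{gauge}
\frac{|\Theta^0[s]|}{1+|v||z-a|}\le e^{-|z-a|^2/4}\,|\Phi_a[s]|\le
(1+|v||z-a|)\,|\Theta^0[s]|.
\end{equation}
On the convex set $\{|z-a|\le1,\ |\lambda_j|\le1\}$, with $|a|\le2R$, the map
$\Phi_a[\tau]$ is bounded by $C\delta$ and is $C\delta$-Lipschitz.

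Let $\mathcal A$ be a maximal $1$-separated subset of $\{|z|\le2R\}$ containing
$0$. For $a\in\mathcal A$, consider the holomorphic map
$G_a=(z-a,\lambda,\delta^{-1}\Phi_a[s^0])$ and the sets
\begin{align*}
S_a&=\{|z-a|\le1,\ |\lambda_j|\le1,\ |\Phi_a[s^0]|\le K_1\delta\},\\
S'_a&=\{|z-a|<2,\ |\lambda_j|<2,\ |\Phi_a[s^0]|<(K_1+1)\delta\}.
\end{align*}
If the constant $K_1$ is large enough, every $\xi$ satisfying (\ref{bad})
belongs to some $S_a$. Apply Lemma 2 to each $G_a$, with $\rho=\eps$. Among the
resulting points there is then some $\xi'\in S_a$ with
$|G_a(\xi')-G_a(\xi)|\le\eps$. Between $\xi$ and $\xi'$, the map $\Phi_a[s^0]$
changes by at most $\eta$ and $\Phi_a[\tau]$ by at most $C\eta$. By
(\ref{gauge}), the inequality (\ref{bad}) holds at $\xi'$ with a larger
constant. It remains to bound the number of points, that is, to prove that
\begin{equation}\label{globvol}
\sum_{a\in\mathcal A}\int_{S'_a}(dd^c|G_a|^2)^N\le C(\ell/\log\ell)^n.
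\end{equation}

For this we combine all the maps $G_a$ into a single potential. Define
$$\phi_a=2\,\re(\bar a\cdot z)-|a|^2+\log(1+|G_a|^2),\qquad
\phi=\log\sum_{a\in\mathcal A}e^{\phi_a}.$$
Each $\phi_a$ is plurisubharmonic, and by convexity
$dd^c\phi\ge\sum_ae^{\phi_a-\phi}dd^c\phi_a$. Moreover $\phi\ge\phi_0\ge0$.
Using (\ref{gauge}) and $|v|\ge1$, we get
$$e^{\phi_a-|z|^2}=e^{-|z-a|^2}(1+|G_a|^2)\le
C\,e^{-|z-a|^2/4}\,|v|^2\bigl(1+\delta^{-2}|\Theta^0[s^0]|^2\bigr),$$
and summation over $a$ yields
\begin{equation}\label{upper}
e^{\phi-|z|^2}\le C|v|^2\bigl(1+\delta^{-2}|\Theta^0[s^0]|^2\bigr).
\end{equation}
On $S'_a$ the right-hand side of (\ref{upper}) is bounded, $G_a$ is bounded,
and $e^{\phi_a-|z|^2}\ge e^{-4}$. Hence $e^{\phi-\phi_a}\le C$ there, and
(\ref{FS}) gives $dd^c|G_a|^2\le C\,dd^c\phi$ on $S'_a$. The sets $S'_a$ have
bounded overlap and lie in the polydisc
$\Delta=\{|z_i|<4R,\ |\lambda_j|<2\}$. So the sum in (\ref{globvol}) is at most
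$C\int_\Delta(dd^c\phi)^N$.

Since $|\Theta^0[s^0]|\le C|v|$, the bound (\ref{upper}) shows that
$\phi\le C\ell$ on
$\Delta^+=\{|z_i|<\ell^{1/2},\ |\lambda_j|<\delta^{-1}\}$. For small $\delta_0$
we have $\log(\ell^{1/2}/4R)\ge\frac18\log\ell$ and
$\log(1/2\delta)\ge\frac12\ell$, so Lemma 1 gives (\ref{globvol}).
\endproof

\proof[Proof of Theorem 1 {\rm (a)}]
Here $\eps=c(\log\ell/\ell)^\gamma$. Let $\Lambda$ be a maximal $1$-separated
subset of $(X,g_k)$. A ball of radius $\rho\ge1$ contains at most $C\rho^{2n}$
of its points. Given a collection $w=(w_a)_{a\in\Lambda}$ of complex affine
maps $\C^n\to\C^m$, viewed as elements of $\C^{m(n+1)}$, set
$$\tau[w]=\sum_{a\in\Lambda}\sigma_{k,a}[w_a],\qquad
\tau^x[w]=\sum_{\dist(a,x)\le4R}\sigma_{k,a}[w_a].$$
By Lemma 4 there is a constant $c_1>0$ such that, if $|w_a|\le c_1\delta$ for
all $a$, then $|\tau[w]|_{C^2}\le\delta$ and the sections $\tau[w]$ are
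asymptotically holomorphic, with bounds independent of $w$. Moreover, over the
ball of radius $3R$ centered at $x$,
\begin{equation}\label{tail}
|\tau[w]-\tau^x[w]|_{C^1}\le C\delta\,e^{-R^2/64}\le\eta.
\end{equation}
The last inequality holds if $\delta_0$ is small enough in terms of $c$,
because $R^2=\ell^{1/2}$.

Assume that $r=1$, and fix a large $k$. Choose a subdivision $(t_i)$ of $[0,1]$
such that $|s_{k,t}-s_{k,t_i}|_{C^1}\le\eta$ for $t\in[t_{i-1},t_i]$. Choose
all the $w_a^i$ independently and uniformly in the ball of radius $c_1\delta$.
Let $w^{i,\theta}=(1-\theta)w^{i-1}+\theta w^i$, and set
$\tau_{k,t}=\tau[w^{i,\theta}]$ for $t=(1-\theta)t_{i-1}+\theta t_i$.

Let $\Lambda_R$ be a maximal $R$-separated subset of $X$. For $x\in\Lambda_R$,
let $\mathcal E_{x,i}$ be the event that
$$|\Theta[s_{k,t_i}+\tau^x[w^{i,\theta}]](y,v)|\le(K+5)\eta
\quad\mbox{for some }\theta\in\Sigma,\ (y,v)\in\mathcal N(x,t_i).$$
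Suppose that $s_{k,t}+\tau_{k,t}$ fails to be $\eta$-transverse at some point,
with $t\in[t_{i-1},t_i]$, and choose $x\in\Lambda_R$ within distance $R$ of
this point. For large $k$ we can apply (\ref{fail}), which gives
$|\Theta[s_{k,t_i}+\tau_{k,t}]|\le4\eta$ at this point for some $v$. By
Proposition 2, $|\Theta[s_{k,t_i}+\tau_{k,t}]|\le K\eta$ at some pair in
$\mathcal N(x,t_i)$. Moving $\theta$ to the nearest element of $\Sigma$ costs
at most $3\eta$, and replacing $\tau$ by $\tau^x$ costs at most $2\eta$ by
(\ref{tail}). Thus $\mathcal E_{x,i}$ occurs. So it suffices to avoid all these
events.

Fix $(y,v)\in\mathcal N(x,t_i)$, and choose $a\in\Lambda$ within distance $1$
of $y$; it is one of the indices occurring in $\tau^x$. In the chart centered
at $a$, the value and the $\partial^0$-derivative of $w_a(z)e^{-|z|^2/4}$ at
$y$ determine $w_a$, through a linear isomorphism with bounded inverse. For
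large $k$ the same holds with $\partial$ in place of $\partial^0$. Therefore
$w_a\mapsto\Theta[\sigma_{k,a}[w_a]](y,v)$ maps onto a space of dimension
$N+q$, with a bounded right inverse. We condition on all variables other than
$w_a^{i-1},w_a^i$, apply (\ref{small}), and sum over $\theta$ and $(y,v)$:
$$\mathrm{Prob}(\mathcal E_{x,i})\le
C\,\eps^{-r}\,(\ell/\log\ell)^n\eps^{-2N}\,\eps^{2(N+q)}=C\,c^{2q-r}.$$

The event $\mathcal E_{x,i}$ involves only the variables $w_a^{i-1},w_a^i$ with
$\dist(a,x)\le4R$. It is therefore independent of the collection of all
$\mathcal E_{x',i'}$ with $\dist(x,x')>8R$ or $|i-i'|>1$. The number of
remaining events is bounded in terms of $n$ alone, because $\Lambda_R$ is
$R$-separated and balls of radius $9R$ are nearly Euclidean for large $k$. If
$c$ is small enough, Lemma 3 completes the proof.

For $r=0$ the argument is the same, with the index $i$ and the parameter
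$\theta$ omitted.
\endproof

\section{Optimality of the estimates}

Set $D=2q-r$, so that $\gamma=n/D$. Identify the last $q$ coordinates of $\C^m$
with $\R^{D}\times\R^r$. If $r=1$, let $\mathbf e$ be the unit vector of the
last real coordinate; if $r=0$, terms involving $\mathbf e$ are to be omitted.

The idea is to build a polynomial map of degree $O(d)$ with $d^n$ prescribed
critical values, forming a $d^{-\gamma}$-dense subset of a $D$-dimensional
wall. The difficulty is that a non-constant perturbation moves different
critical values by different amounts, which could open gaps in the wall. We
prevent this by placing the critical points on a thin Cantor set and letting
the corresponding pieces of the wall overlap at every scale. A similar
mechanism underlies the blenders of Bonatti and D\'\i az \cite{BD}.

\begin{lemma}
There exist constants $C$ and $K$ such that, for every $d=2^{D\nu}$ with
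$\nu\ge1$ an integer, there are a set $Y\subset\R$ of $d$ points, with
$Y^n\subset\frac12B$, and a map $Q:Y^n\to\R^D\times\R^r$ bounded by $C$, with
the following properties:

$(i)$ $\prod_{y'\in Y\setminus\{y\}}|y-y'|\ge e^{-Cd}$ for all $y\in Y$;

$(ii)$ if $\tau_t:Y^n\to\R^D\times\R^r$ are $1$-Lipschitz maps bounded by $1$
and continuous in $t$, then there exist $\zeta\in Y^n$ and $t\in T$ such that
$$|Q(\zeta)+K(2t-1)\mathbf e+\tau_t(\zeta)|\le Cd^{-\gamma}.$$
\end{lemma}

\proof
Let $b=2^{D+1}\sqrt n$, and fix $\rho>0$ with $2b\rho<2^{-(n+2)}$. Let $Y$ be
the set of sums $\sum_{j=1}^\nu a_j\rho^j$ with digits
$a_j\in\{0,\dots,2^D-1\}$. Given $y\in Y$, at most $2^{-D(j-1)}d$ points of $Y$
first differ from $y$ at the $j$-th digit, and they lie at distance at least
$\rho^j/2$ from $y$. Since $\sum_j2^{-D(j-1)}\log(2\rho^{-j})<\infty$, this
proves $(i)$. A point of $Y^n$ is described by $\nu$ vector digits, each taking
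$2^{nD}$ values. Two points with the same first $j-1$ digits are within
distance $b\rho^j$. In particular $Y^n\subset\frac12B$.

To each $\zeta\in Y^n$ we attach closed cubes $W_j(\zeta)\subset V_j(\zeta)$ in
$\R^D$, depending only on its first $j$ digits. Start with $V_0=[-1,1]^D$. Cut
$V_{j-1}(\zeta)$ into $2^{nD}$ equal cubes, labelled by the possible values of
the $j$-th digit, and let $W_j(\zeta)$ be the one selected by $\zeta$. Let
$V_j(\zeta)$ be the concentric cube obtained by dilating $W_j(\zeta)$ by the
factor $1+2^{-j}$. The half-side of $V_j(\zeta)$ lies between $2^{-nj}$ and
$e\,2^{-nj}$, so all the cubes stay in a fixed bounded set. A point outside
$V_j(\zeta)$ is at distance at least $2^{-(n+1)j}$ from $W_j(\zeta)$. Define a
$1$-Lipschitz function on $\R^D$ by
$$\Pi_\zeta(u)=\sum_{j=1}^\nu2^{-j}\,\dist(u,W_j(\zeta)).$$
Let $x_\zeta$ be the center of $V_\nu(\zeta)$. We set $Q(\zeta)=x_\zeta$ if
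$r=0$, and $Q(\zeta)=(x_\zeta,\Pi_\zeta(x_\zeta))$ if $r=1$.

Write $\tau_t=(\tau'_t,\tau''_t)$, with $\tau''_t=0$ if $r=0$. Fix $t$, set
$u_\zeta=-\tau'_t(\zeta)\in V_0$, and consider
$$\Psi(t)=\min_{\zeta\in Y^n}\bigl(\Pi_\zeta(u_\zeta)+\tau''_t(\zeta)\bigr).$$
We claim that $u_\zeta\in V_\nu(\zeta)$ whenever $\zeta$ achieves the minimum.
If not, let $j\ge1$ be the first index with $u_\zeta\notin V_j(\zeta)$. Since
$u_\zeta\in V_{j-1}(\zeta)$, we can choose digits successively to obtain
$\zeta'$, with the same first $j-1$ digits as $\zeta$, such that
$u_\zeta\in W_i(\zeta')$ for all $i\ge j$. Then
$\Pi_{\zeta'}(u_\zeta)\le\Pi_\zeta(u_\zeta)-2^{-(n+2)j}$, and therefore
$$\Pi_{\zeta'}(u_{\zeta'})+\tau''_t(\zeta')\le
\Pi_\zeta(u_\zeta)+\tau''_t(\zeta)-2^{-(n+2)j}+2b\rho^j<\Psi(t),$$
a contradiction. So every minimizer satisfies
$|x_\zeta-u_\zeta|\le C2^{-n\nu}=Cd^{-\gamma}$. This proves $(ii)$ for $r=0$.

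If $r=1$, the function $\Psi$ is continuous and bounded by a constant $K$
independent of $\nu$ and $\tau$. Hence $\Psi(t)+K(2t-1)=0$ for some $t$. For
this $t$ and a minimizer $\zeta$, the vector in $(ii)$ equals
$(x_\zeta-u_\zeta,\Pi_\zeta(x_\zeta)-\Pi_\zeta(u_\zeta))$, which has norm at
most $Cd^{-\gamma}$.
\endproof

\begin{proposition}
For every $d=2^{D\nu}$, $\nu\ge1$, there is a family of polynomial maps
$F_t:\C^n\to\C^m$, of degree at most $Cd$ and with coefficients bounded by
$e^{Cd}$, with the following property. For any family of $C^1$ maps
$\tau_t:B\to\C^m$ with $|\tau_t|_{C^1}\le1$, there exist $t\in T$ and $z\in B$
such that $|(F_t+\tau_t)(z)|\le Cd^{-\gamma}$ and the differential of
$F_t+\tau_t$ at $z$ is not surjective.
\end{proposition}

\proof
Take $Y$ and $Q$ from Lemma 5, and let $P$ be the monic polynomial of degree
$d$ vanishing on $Y$. By Lagrange interpolation in each variable, extend $Q$ to
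a polynomial map $\C^n\to\C^q$ of degree less than $nd$. By $(i)$, its
coefficients are bounded by $e^{Cd}$. We also have $|P'|\ge e^{-Cd}$ on $Y$,
and $|P''|\le e^{Cd}$ on the unit disc. So we can choose a number $A=e^{C'd}$,
larger than $10(n+m)$ and than $d^\gamma$, such that $|\partial Q|\le A$ on $B$
and such that, for each $y\in Y$, the polynomial $P$ has a holomorphic local
inverse $\psi_y$ on the disc of radius $A^{-1}$, with $\psi_y(0)=y$ and
$|\psi_y'|\le A$. Set $M=A^9$ and $F_t=F+K(2t-1)\mathbf e$, where
$$F=\begin{cases}
\bigl(MP(z_1),\dots,MP(z_{m-1}),\ Q(z)+M\sum_{i=m}^nP(z_i)^2\bigr)&
\mbox{if }m\le n,\\[2pt]
\bigl(MP(z_1),\dots,MP(z_n),\ Q(z)\bigr)&\mbox{if }m>n.
\end{cases}$$

Given $\tau_t$, apply $(ii)$ to its last $q$ components to obtain $\zeta$ and
$t$. Let $(p,\lambda)$ range over the closed polydisc of radius $A^{-6}$ in
$\C^N$, and set $z_i=\psi_{\zeta_i}(p_i)$. Then $P(z_i)=p_i$,
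$|P'(z_i)|\ge A^{-1}$ and $|z-\zeta|\le A^{-4}$.

Assume that $m\le n$. Define continuous complex-valued functions $b_i$ of
$(p,\lambda)$ by the identity
$\re(\partial Q+v\cdot\nabla\tau_t)=\re\sum b_i\,dz_i$ at the point $z$, where
$v=(\lambda,1)$. They satisfy $|b_i|\le2A$. Consider the equations
$$p_j=-\frac{\tau_t^j(z)}{M},\quad
\lambda_j=-\frac{b_j}{MP'(z_j)}\quad(j<m),\qquad
p_i=-\frac{b_i}{2MP'(z_i)}\quad(i\ge m).$$
The right-hand sides are bounded by $2A^{-7}\le A^{-6}$, so there is a solution
by Brouwer's fixed point theorem. The first equations say that the first $m-1$
components of $F_t+\tau_t$ vanish at $z$. The others say that
$\re(v\cdot\nabla(F_t+\tau_t))=0$ at $z$, so the differential is not
surjective. If $m>n$, we solve only the equations $p_j=-\tau_t^j(z)/M$ for
$j\le n$; the differential is never surjective in that case.

In both cases the first $m-q$ components of $F_t+\tau_t$ vanish at $z$. The
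last $q$ components differ from the vector in $(ii)$ by at most
$(A+1)A^{-4}+nMA^{-12}\le d^{-\gamma}$.
\endproof

\proof[Proof of Theorem 2 {\rm (b)}]
The maps of Proposition 3 satisfy $|F_t|_{C^1(B^+)}\le e^{C_1d}$ for some
constant $C_1$. Take the largest $d=2^{D\nu}$ with $C_1d\le\ell$, and set
$f_t=\delta F_t$. Then $|f_t|_{C^1(B^+)}\le1$ and $d\ge\ell/C$. It suffices to
apply Proposition 3 to $\tau_t/\delta$.
\endproof

\proof[Proof of Theorem 1 {\rm (b)}]
Since $\sup|z|^je^{-|z|^2/16}\le(8j)^{j/2}$ for $j\ge1$, the maps of
Proposition 3 satisfy $\|F_t\|\le e^{C_1d\log d}$ for some constant $C_1$. For
each integer $j$ larger than a suitable $j_0$, let $d_j$ be the largest number
of the form $2^{D\nu}$ with $e^{C_1d_j\log d_j}\le2^j$. Then
$d_j\ge j/(C\log j)$. Let $F_{j,t}$ be the corresponding family, so that
$\|2^{-j}F_{j,t}\|\le1$.

Choose distinct points $x_j\in X$. The support of $\sigma_{k,x_j}[f]$ has
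diameter $O(k^{-1/3})$ for the metric $g$. We can therefore choose integers
$j(k)\to\infty$ such that the terms of the sum
$$s_{k,t}=\sum_{j_0<j\le j(k)}\sigma_{k,x_j}[2^{-j}F_{j,t}]$$
have disjoint supports. Then $|s_{k,t}|\le1$, and these families are
asymptotically holomorphic by Lemma 4.

Suppose that $|\tau_t|_{C^1}\le\delta$. In any of our charts, the map
$e^{|z|^2/4}\tau_t$ has ordinary $C^1$ norm at most $C_2\delta$ over $B$, for
some constant $C_2$. Choose $j$ with $C_2\delta\le2^{-j}<2C_2\delta$, and take
$k$ so large that $j\le j(k)$. Over $B$, in the chart centered at $x_j$,
$$s_{k,t}+\tau_t=2^{-j}e^{-|z|^2/4}(F_{j,t}+\tilde\tau_t),\qquad
|\tilde\tau_t|_{C^1(B)}\le1.$$
At the point and parameter given by Proposition 3, this section has norm at
most $C\delta d_j^{-\gamma}$. Its covariant derivative there differs from a
non-surjective map by a term of order zero, which is also bounded by
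$C\delta d_j^{-\gamma}$. Since $d_j\ge\ell/(C\log\ell)$, the result follows.
\endproof

\begin{remark} \rm
The two theorems differ by a power of $\log\ell$ because a bounded limit
section is defined on all of $\C^n$, with Gaussian growth in a holomorphic
trivialization. This allowed us to apply Lemma 1 with a ratio of radii which is
a power of $\ell$, rather than a constant. Our results concern the dependence
of $\eta$ on $\delta$. They do not determine the best constants, nor answer
Donaldson's question about the largest transversality attained by any
normalized sequence of sections, which is studied in \cite{S}.
\end{remark}

\end{document}
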